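\documentclass[twoside]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\NC}{\ensuremath{\mathsf{NC}}}
\newcommand{\mc}{\mathcal}
\newcommand{\Ot}{\widetilde O}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\df}{def}

\begin{document}
\title{\bfseries\sffamily Deterministic Parallel Matching in Sublinear Time\\ when the Graph is not Bipartite}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic parallel algorithm, using polynomially many
processors, which finds a maximum matching in an arbitrary graph on $n$
vertices in time $\sqrt n\,(\log n)^{O(1)}$, and a matching within a factor
$1-\varepsilon$ of maximum in time $\varepsilon^{-1}(\log n)^{O(1)}$.
\end{abstract}

\noindent {\bf Keywords:} Maximum matching, parallel algorithm,
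derandomization, blossom, matroid union
\vspace{1cm}

A graph $G=(V,E)$ on an even number $n$ of vertices has a perfect matching
exactly when
\[
\Pf \mathbf T = \sum_{M \text{ perfect}} \pm \prod_{e \in M} x_e
\]
is not the zero polynomial, where $\mathbf T$ is the antisymmetric matrix
with an indeterminate $x_e$ for each edge \cite{Tutte47}. Evaluating at a
random point leads to randomized algorithms which find a maximum matching in
polylogarithmic time with polynomially many processors \cite{Lovasz,KUW,MVV}.
It is a long-standing problem to decide how fast this can be done without
random bits.

For bipartite graphs the problem is now solved. The first deterministic
algorithms with polynomially many processors and sublinear running time were
those of Goldberg, Plotkin and Vaidya \cite{GPV}, with time about $n^{2/3}$,
and (for sparse graphs) of Goldberg, Plotkin, Shmoys and Tardos \cite{GPST},
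with time about $|E|^{1/2}$. Recently Chatterjee, Ghosh, Gurjar, Raj and
Thierauf \cite{CGGRT} reached polylogarithmic time. Their criterion rests on
counting the zeros of a Wronskian; see \cite{KS} for a short account.

Much less is known for general graphs. Svensson and Tarnawski \cite{ST},
extending \cite{FGT}, obtain polylogarithmic time with $n^{O(\log^2 n)}$
processors. With polynomially many processors one can come within a factor
$1-\varepsilon$ of the maximum in polylogarithmic time when $\varepsilon$ is
fixed \cite{FGHP}, and there is a deterministic method whose number of rounds
is a large power of $1/\varepsilon$ \cite{FMU}. For the exact problem we know
of no published deterministic algorithm with polynomially many processors
and time $o(n)$. That is, even the analog of the theorem of Goldberg, Plotkin
and Vaidya has been missing.

In this note we supply such an algorithm, with time $\sqrt n$ up to
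logarithmic factors. This falls short of polylogarithmic time, which remains
open. The main step is to show that $O(L \log^2 n)$ rounds, each built from
bipartite matching problems and searches for a single augmenting path, bring
a matching within $4n/L$ edges of the maximum.

The closest earlier work is the sequential randomized algorithm of
\cite{OpenAI}. We take from it the representation of a matching by ``rows''
and ``bins,'' itself a form of Edmonds' blossom structure \cite{Edmonds1}, and
the idea that each exposed vertex should support bins of total size about
$L$. There this condition is an invariant, which is repaired after each
operation. Here it is replaced by a potential function that appears only in
the analysis, and we show how to carry out many operations at once.

\section{Disjoint Paths, Odd Cuts and Frames}

All algorithms below are deterministic and run on a PRAM with $n^{O(1)}$
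processors. We write $\Ot(t)$ for $t\,(\log n)^{O(1)}$, and we say that a task
is in \NC{} if it can be done in time $\Ot(1)$. Reachability in a directed
graph is such a task. The size of a maximum matching of $G$ is denoted $\nu$,
and the {\em deficit} of a matching $M$ is $\df M = \nu - |M|$.

\subsection{Disjoint Paths}

The theorem of \cite{CGGRT} states that one can decide in \NC{} whether a
bipartite graph has a perfect matching, and find one if it does. We use it in
the following standard form. Disjoint paths are always vertex-disjoint, and a
path may consist of one vertex.

\begin{lemma}
\label{lem:menger}
Given a directed graph and sets of vertices $S$ and $T$, one can find in
\NC{} a largest family of disjoint paths from $S$ to $T$, and a set of
vertices of the same cardinality which meets every path from $S$ to $T$.
\end{lemma}

\begin{proof}
For each $h$ form a bipartite graph with left vertices $v^+$, right vertices
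$v^-$, the edges $v^+v^-$, and an edge $v^+w^-$ for each arc $v \to w$. Add $h$
left vertices joined to all $s^-$ with $s \in S$, and $h$ right vertices joined
to all $t^+$ with $t \in T$. A perfect matching encodes $h$ disjoint paths from
$S$ to $T$, possibly together with some cycles, and every family of $h$ such
paths arises in this way. We try all $h$ in parallel. The separator provided
by Menger's theorem is then found by reachability in the residual network.
\end{proof}

\subsection{Odd Cuts}

For a set of vertices $S$, let $\delta(S)$ be the set of edges with exactly one
end in $S$. A family of sets is {\em laminar} if any two of its members are
nested or disjoint. The following is Edmonds' duality theorem for perfect
matchings \cite{Edmonds2}; see also \cite[Chapters 25 and 26]{Schrijver}. We
will never need to compute the objects it provides.

\begin{thm}
\label{thm:edmonds}
Let $c$ be a real weight function on the edges of a graph that has a perfect
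matching. There are real numbers $y(a)$ for the vertices, a laminar family
$\mc L$ of odd sets of vertices, and numbers $z(S)>0$ for $S \in \mc L$, such
that
\begin{equation}
\label{eq:dual}
c(ab) \geq y(a) + y(b) + \sum_{S \in \mc L:\ ab \in \delta(S)} z(S)
\end{equation}
for every edge $ab$. Moreover, every perfect matching of minimum weight uses
only edges for which equality holds, and has exactly one edge in $\delta(S)$
for each $S \in \mc L$.
\end{thm}

\subsection{Frames}

A nonempty set $D \subseteq V$ is {\em factor-critical} if $G[D \setminus \{v\}]$
has a perfect matching for every $v \in D$. A {\em frame} is a matching $M$
together with a partition of $V$ into a set $U$, a set $A$ whose elements are
called {\em rows}, and a family $\mc D$ of factor-critical sets called
{\em bins}. We require that $M$ consist of
\begin{itemize}
\item a perfect matching of $G[U]$;
\item for each bin $D$, a matching of $G[D]$ which misses one vertex;
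\item for each row, an edge from that row to a bin.
\end{itemize}
A bin is {\em free} if it contains a vertex exposed by $M$. Every other bin
$D$ is matched to a unique row $a(D)$. Thus the set $\mc F$ of free bins
satisfies
\begin{equation}
\label{eq:free}
|\mc F| = |\mc D| - |A| = n - 2|M|.
\end{equation}

An {\em assignment} is an injection $A \to \mc D$ which sends each row to a bin
containing one of its neighbors. A set of bins is {\em independent} if it is
disjoint from the image of some assignment. The images of assignments are the
bases of a transversal matroid on $\mc D$, so the independent sets form the
dual matroid. This matroid depends on $A$ and $\mc D$ but not on $M$.

Let $\Gamma$ be the directed graph on $\mc D$ with an arc $D \to D'$ whenever
$D' \neq D$ is not free and $a(D')$ has a neighbor in $D$. No arc enters a free
bin. A {\em linkage} of a set $\mc X$ of bins is a family of $|\mc X|$ disjoint
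paths in $\Gamma$ from $\mc F$ to $\mc X$. The next lemma is due to Ingleton
and Piff \cite{IP}.

\begin{lemma}
\label{lem:link}
A set of bins is independent if and only if it has a linkage.
\end{lemma}

\begin{proof}
To {\em shift} along a path $D_0 \to D_1 \to \cdots \to D_r$ means to reassign
$a(D_i)$ to $D_{i-1}$ for $1 \leq i \leq r$. Shifting along all paths of a
linkage of $\mc X$ produces an assignment which avoids $\mc X$.

Conversely, let $\alpha$ be an assignment which avoids $\mc X$, and consider
the arcs $\alpha(a(D)) \to D$ for those $D \notin \mc F$ with
$\alpha(a(D)) \neq D$. At most one of them enters, and at most one leaves, each
bin. None leaves a bin of $\mc X$. If $D \notin \mc F$ lies in $\mc X$ or is the
tail of one of these arcs, then $\alpha(a(D)) \neq D$, so one of the arcs
enters $D$. Following the arcs backward from $\mc X$ therefore gives a linkage.
\end{proof}

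\section{Statement of Results}

\begin{thm}
\label{thm:main}
Let $G$ be an arbitrary graph on $n$ vertices. Deterministically, and with
$n^{O(1)}$ processors, one can find
\begin{enumerate}
\item\label{item:approx} for any integer $1 \leq L \leq n$, a matching with
more than $\nu - 4n/L$ edges in time $\Ot(L)$;
\item\label{item:exact} a maximum matching in time $\Ot(\sqrt n)$.
\end{enumerate}
\end{thm}

The implied constants are absolute. In particular, the polynomial bounding the
number of processors in part~\ref{item:approx} does not depend on $L$. Its
degree is large, and we have made no attempt to reduce it.

The bound in part~\ref{item:exact} agrees, up to logarithms, with the number
of phases in the sequential algorithm of Micali and Vazirani \cite{MV}. Our
rounds are not their phases, however: the augmenting paths we use need not be
shortest, and we never construct a maximal disjoint family of them.

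\subsection{In Terms of the Matching Number}

The number of vertices may be replaced by the size of the answer.

\begin{thm}
\label{thm:nu}
Deterministically, and with $n^{O(1)}$ processors, one can find
\begin{enumerate}
\item for any $0<\varepsilon<1$, a matching with at least $(1-\varepsilon)\nu$
edges in time $\Ot(1/\varepsilon)$;
\item a maximum matching in time $\Ot(1+\sqrt{\nu})$.
\end{enumerate}
\end{thm}

To deduce this from Theorem~\ref{thm:main}, find a maximal matching in \NC{}
\cite{Luby}, and let $C$ be the set of vertices it covers. Then
$|C| \leq 2\nu$, and $V \setminus C$ spans no edge. Using
Lemma~\ref{lem:menger}, find a largest matching $N$ between $C$ and
$V \setminus C$, and let $C'$ be the set of vertices outside $C$ that it covers.
Augmenting $N$ leads to a maximum matching of $G$ which still covers $C'$. By
the choice of $N$, this matching covers no other vertex outside $C$. Thus
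$G[C \cup C']$ has matching number $\nu$ and at most $3\nu$ vertices. We apply
Theorem~\ref{thm:main} to this graph. For the first statement we take
$L = \lceil 12/\varepsilon \rceil$, or use the exact algorithm if this exceeds
the number of vertices.

\subsection{For Prescribed Degrees}

Given $f : V \to \mathbb Z$ with $0 \leq f \leq \deg$, an {\em $f$-factor} is a
spanning subgraph in which each vertex $v$ has degree $f(v)$. Tutte's local
construction \cite{Tutte54} reduces the search for an $f$-factor to the search
for a perfect matching in a graph with at most $4|E|$ vertices.
Theorem~\ref{thm:main} therefore finds an $f$-factor, or shows that there is
none, in time $\Ot(1+|E|^{1/2})$.

\section{A Remark on Polylogarithmic Time}

The proof provides two ways to deal with a deficit of order $K$. One finds
augmenting paths one at a time and takes time $\Ot(K)$. The other takes time
$\Ot(n/K)$, since each of its rounds is only guaranteed to make progress of
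order $K$ on a potential whose range is $n$. The exponent $1/2$ comes from the
point where these bounds meet.

To place matching in \NC{} it would be enough to reduce any deficit by a
fraction $(\log n)^{-O(1)}$ of itself in polylogarithmic time. (By
\cite{AV}, an \NC{} algorithm for a weighted decision problem would also be
enough.) Lemma~\ref{lem:menger} moves many exposed vertices over long
distances when the blossoms are already known, and Lemma~\ref{lem:one} below
moves one exposed vertex through any number of unknown blossoms. We do not
know how to do both at the same time.

\section{The Proof of Theorem~\ref{thm:main}}

Throughout, $\ell = \lfloor \log_2 n \rfloor + 1$.

\subsection{Case: small deficit}

A small deficit is removed one unit at a time, by the following lemma.

\begin{lemma}
\label{lem:one}
Given a graph and a matching $M$, one can find in \NC{} an $M$-augmenting path
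or determine that there is none.
\end{lemma}

Call a simple path an {\em $M$-path} if its edges lie alternately in and out of
$M$, and its first and last edges lie in $M$. An augmenting path is either an
edge between exposed vertices, or an $M$-path extended at its ends to two
distinct exposed vertices. It therefore suffices to find an $M$-path between
$u$ and $v$ for every pair $u,v$ that has one. For this we may delete the
exposed vertices and assume that $M$ is perfect.

A {\em bundle} is the edge set of a union of at most $13$ disjoint $M$-paths.
Its {\em type} is the set of pairs of ends of these paths; there are $n^{O(1)}$
types. Put $c=0$ on $M$, and let $c$ take distinct positive powers of $2$ as
values on the other edges. The weight of a bundle determines its edges outside
$M$, and these together with the type determine the bundle. Hence each type
that occurs has a unique bundle of least weight, which we call {\em optimal}.

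The algorithm keeps a table with at most one bundle of each type. Initially
the table contains only the empty bundle. In one step we form all unions of
three entries of the table (repetitions allowed) and at most $15$ further edges
of $G$, and among those unions which are bundles we store the lightest of each
type. A step is in \NC, since there are polynomially many unions and the
weights have $O(n^2)$ bits. An optimal bundle, once stored, is never displaced.
We will show that after $2\ell$ steps the table contains every optimal
$M$-path.

Let $P$ be the optimal $M$-path from $u$ to $v$, with edges $e_1, \ldots, e_r$ in
order. Then $r$ is odd, and $e_i \in M$ exactly when $i$ is odd. If $r=1$ then
$P$ is found in the first step, so suppose $r \geq 3$.

Adjoin vertices $s,t$ and edges $su, tv, st$ to the graph, with weights $0$, $0$
and $c(P)$. Then
\[
N_0 = M \cup \{st\} \qquad \mbox{and} \qquad
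N_1 = (M \mathbin{\triangle} P) \cup \{su, tv\}
\]
are perfect matchings of weight $c(P)$. This is the minimum. Indeed, a perfect
matching which avoids $st$ contains a perfect matching of $G-u-v$, and the
symmetric difference of the latter with $M$ contains an $M$-path from $u$ to $v$.
Take $y$, $z$ and $\mc L$ from Theorem~\ref{thm:edmonds}. Equality holds in
(\ref{eq:dual}) on $M \cup P$. For $S \in \mc L$, the cut $\delta(S)$ contains at
most one edge of $M$. It meets the cycle $N_0 \mathbin{\triangle} N_1$, which
contains $P$, either not at all or in one edge of $N_0$ and one edge of $N_1$.

\begin{lemma}
\label{lem:closed}
Let $X \subseteq P$ be a bundle such that, for every $S \in \mc L$,
\begin{equation}
\label{eq:closed}
\delta(S) \cap (X \setminus M) \neq \emptyset \qquad \mbox{implies} \qquad
\delta(S) \cap M \subseteq X.
\end{equation}
Then $X$ is optimal.
\end{lemma}

\begin{proof}
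For a set of edges $Y$ put
$\sigma_S(Y) = |\delta(S) \cap (Y \setminus M)| - |\delta(S) \cap Y \cap M|$.
Let $Y$ be a bundle of the same type as $X$. Add (\ref{eq:dual}) over
$Y \setminus M$ and subtract the corresponding equalities over $Y \cap M$. This
gives
\[
c(Y) \geq - \sum_{a \text{ an end}} y(a) + \sum_{S \in \mc L} z(S)\, \sigma_S(Y),
\]
with equality when $Y=X$. So it is enough to show that
$\sigma_S(Y) \geq \sigma_S(X)$ for each $S \in \mc L$.

Let $m = |\delta(S) \cap M| \leq 1$, and let $\tau$ be the number of pairs in the
type which are separated by $S$. A path whose ends are not separated crosses
$\delta(S)$ an even number of times, so it has $\sigma_S \geq 0$. A path whose
ends are separated has $\sigma_S \geq 1$, unless it uses the edge of
$\delta(S) \cap M$, in which case it has $\sigma_S \geq -1$. Thus
\begin{equation}
\label{eq:sigma}
\sigma_S(Y) \geq 0 \quad \mbox{if } \tau = 0, \qquad\qquad
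\sigma_S(Y) \geq \tau - 2m \quad \mbox{if } \tau \geq 1.
\end{equation}
We check that $X$ attains these bounds. It has at most two edges in
$\delta(S)$. If it has none, then $\tau = \sigma_S(X) = 0$. If it has two, then
exactly one lies in $M$, so $m=1$, $\sigma_S(X)=0$ and $\tau \in \{0,2\}$. If it
has exactly one, then $\tau=1$. When that edge lies in $M$ we have $m=1$ and
$\sigma_S(X)=-1$; otherwise (\ref{eq:closed}) gives $m=0$, and $\sigma_S(X)=1$.
In each case (\ref{eq:sigma}) is an equality for $X$.
\end{proof}

Regard $1, \ldots, r$ as the vertices of a convex polygon. Call $i$ and $j$
{\em neighbors} if $|i-j|=1$, or if $i \neq j$ and $e_i, e_j \in \delta(S)$ for
some $S \in \mc L$. The segments joining neighbors do not cross. For if $S$ and
$S'$ gave crossing segments, then the cycle $N_0 \mathbin{\triangle} N_1$ would
meet each of $S \cap S'$, $S \setminus S'$ and $S' \setminus S$, contrary to
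laminarity. Extend these segments to a triangulation of the polygon.

For $I \subseteq \{1, \ldots, r\}$, let $\partial I$ be the set of indices outside
$I$ which have a neighbor in $I$, and put
\[
X(I) = \{ e_i : i \in I \} \cup \{ e_i : i \in \partial I,\ i \text{ odd} \}.
\]
If $i$ is even and $e_i \in X(I)$, then $i \in I$, so $X(I)$ contains $e_j$ for
every odd neighbor $j$ of $i$. It follows that $X(I)$ is a union of disjoint
$M$-paths. It also follows that $X(I)$ satisfies (\ref{eq:closed}), because if
such an $e_i$ lies in $\delta(S)$, then any edge of $\delta(S) \cap M$ lies on $P$.
If one of the paths of $X(I)$ ends with $e_j$, where $j<r$, then $j$ or $j+1$
belongs to $\partial I$. So there are at most $|\partial I|+1$ paths, and
Lemma~\ref{lem:closed} shows that
\begin{equation}
\label{eq:opt}
X(I) \text{ is an optimal bundle whenever } |\partial I| \leq 12.
\end{equation}

The rest is the usual balancing argument for graphs of bounded treewidth
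(cf.~\cite{Bodlaender}). Deleting the corners of a triangle of the
triangulation leaves three arcs of the polygon, some possibly empty, and
indices in different arcs are not neighbors. For any set $Q$ of indices, some
triangle leaves at most $|Q|/2$ elements of $Q$ in each arc. To find one, start
anywhere and repeatedly cross a side beyond which lies more than half of $Q$.
No side is crossed in both directions, and the triangles form a tree, so the
walk stops.

Intersecting $I$ with the three arcs of such a triangle gives sets
$I_1, I_2, I_3$; we call this {\em splitting $I$ by $Q$}. Each $\partial I_b$
consists of corners of the triangle and elements of $\partial I$ in the $b$th
arc. Moreover $X(I_b) \subseteq X(I)$, and $X(I)$ is the union of $X(I_1)$,
$X(I_2)$, $X(I_3)$ and at most $|\partial I|+3$ further edges.

We claim that if $|\partial I| \leq 9$ and $|I| < 2^h$, then $X(I)$ is in the table
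after $2h$ steps. This is clear for $h=0$. For $h \geq 1$, split $I$ by $I$. Each
part $J$ has $|J| < 2^{h-1}$ and $|\partial J| \leq 12$. Now split each $J$ by
$\partial J$. Each resulting part $J'$ has $|\partial J'| \leq 6+3$, so by
induction $X(J')$ is in the table after $2h-2$ steps. By (\ref{eq:opt}), the
next step stores each $X(J)$, and the step after that stores $X(I)$.

Taking $I = \{1, \ldots, r\}$ and $h=\ell$ shows that $P$ is stored, which proves
Lemma~\ref{lem:one}.

\subsection{Case: large deficit}

We now prove part~\ref{item:approx} of the theorem. First note a consequence of
Lemma~\ref{lem:one}. Given a bin $D$ of a frame and any $v \in D$, we can find a
perfect matching of $G[D \setminus \{v\}]$ in \NC, since one exists and $M$
supplies a matching with at most one edge fewer. Hence, given a linkage of
$\mc X$, we can shift along its paths and repair all the bins in parallel. This
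makes every bin of $\mc X$ free without changing $|M|$, $U$, $A$ or $\mc D$.

The algorithm starts from the frame in which $M$ is empty and every vertex is
a bin. It repeats the following round, which consists of Steps 1 and 2 and one
of Steps 3 and 4.

\medskip
\noindent {\bf Step 1: move the exposed vertices.}
Adjoin to $\Gamma$ a new node for each $v \in V \setminus A$, with an arc
$D \to v$ whenever $v \notin D$ has a neighbor in $D$. Find a largest family of
disjoint paths from $\mc F$ to the new nodes, and let $k$ be its size. If
$k < 8n/L$, stop and return $M$.

Otherwise let $B_j \to v_j$ be the last arc of the $j$th path, and choose a
neighbor $u_j \in B_j$ of $v_j$. The bins $B_1, \ldots, B_k$ are distinct and have a
linkage, and the vertices $v_1, \ldots, v_k$ are distinct. Make all the $B_j$
free. From now on $M$, $\mc F$ and $\Gamma$ refer to the new frame. If $v_j$ lies
in a bin, call that bin $C_j$; note that $C_j \neq B_j$.

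\medskip
\noindent {\bf Step 2: separate them.}
For each of the $\ell$ binary digits and each of its two values, let $T$ be the
set of $j \in \{1, \ldots, k\}$ for which that digit has that value. Apply
Lemma~\ref{lem:menger} in $\Gamma$ to the sets
\[
\mc F \setminus \{B_j : j \in T\} \qquad \mbox{and} \qquad
\{C_j : j \in T,\ v_j \notin U\}.
\]
(This use of binary digits is the one in the isolating cuts lemma of Li and
Panigrahi \cite{LP}.) Let $g$ be the largest number of paths found for any $T$,
and let $\mc Z$ be the union of the $2\ell$ separators. Then
$|\mc Z| \leq 2\ell g$. Given $j$ and a free bin $B \neq B_j$, there is a $T$ with
$j \in T$ and $B \notin \{B_i : i \in T\}$. Therefore
\begin{equation}
\label{eq:sep}
\text{every path in } \Gamma - \mc Z \text{ from a free bin to } C_j
\text{ starts at } B_j.
\end{equation}
If $g \geq k/(16 \ell L)$ perform Step 3, and otherwise perform Step 4.

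\medskip
\noindent {\bf Step 3: augment.}
Take a set $T$ which gave $g$ paths. These paths avoid the bins $B_j$ with
$j \in T$, since no arc enters a free bin. Shift along them, so that their $g$
terminal bins become free while the $B_j$ with $j \in T$ remain free. For each
terminal bin choose one $j \in T$ for which it equals $C_j$. Rematch the insides
of $B_j$ and $C_j$ so as to expose $u_j$ and $v_j$, add the edge $u_jv_j$ to $M$,
and move both bins into $U$. The result is a frame whose matching has $g$ more
edges.

\medskip
\noindent {\bf Step 4: grow.}
This step leaves $M$ unchanged. Let $\mc R$ be the set of bins reachable from
$\mc F \setminus \mc Z$ in $\Gamma - \mc Z$.
\begin{enumerate}
\item[(a)] Move each bin outside $\mc R \cup \mc F$ into $U$, together with its
row. Replace each free bin of $\mc Z$ by the singleton consisting of its exposed
vertex, and move its other vertices into $U$. Discard every index $j$ such that
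$B_j \in \mc Z$ or $v_j$ is one of these exposed vertices. At most $2|\mc Z|$
indices are discarded. For each remaining $j$, either $C_j \in \mc R$ or $v_j$
now lies in $U$.
\item[(b)] For each remaining $j$ with $C_j \in \mc R$, let $\mc W_j$ be the set of
bins from which $C_j$ can be reached in $\Gamma[\mc R]$. Merge the bins of
$\mc W_j$ and the rows matched to them into one new bin $B_j'$.
\item[(c)] For each edge of $M$ in $U$ which contains $v_j$ for some remaining
$j$, choose one such $j$. Make $v_j$ a row, and make the other end of the edge a
singleton bin $S_j$.
\end{enumerate}

\begin{lemma}
\label{lem:merge}
The sets $\mc W_j$ are disjoint, $B_j$ is the only free bin of $\mc W_j$, and
$B_j'$ is factor-critical. Consequently Step 4 produces a frame, in which each
$B_j'$ is free.
\end{lemma}

\begin{proof}
Each $D \in \mc W_j$ can be reached in $\Gamma[\mc R]$ from a free bin. Any such
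free bin reaches $C_j$, so by (\ref{eq:sep}) it is $B_j$. This proves the first
two assertions. Notice also that any path in $\Gamma[\mc R]$ which ends in
$\mc W_j$ lies entirely in $\mc W_j$.

Let $v \in B_j'$. Suppose first that $v$ lies in a bin $D \in \mc W_j$. Shift along
a path from $B_j$ to $D$. Then $D$ receives no row and every other bin of $\mc W_j$
receives one. Since the bins are factor-critical, this extends to a perfect
matching of $B_j' \setminus \{v\}$.

Suppose instead that $v = a(D)$, where $D \in \mc W_j$ and $D \neq B_j$. A path from
$D$ to $C_j$ avoids the free bin $B_j$. Delete $v$ and shift along this path. Now
$B_j$ and $C_j$ are the only bins of $\mc W_j$ without a row, and we join them by
the edge $u_jv_j$. This again extends to a perfect matching of
$B_j' \setminus \{v\}$.
\end{proof}

A round consists of a bounded number of stages, each made up of polynomially
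many independent reachability computations or applications of Lemmas
\ref{lem:menger} and \ref{lem:one}. So each round is in \NC. The next lemma
shows that the matching returned has deficit less than $4n/L$.

\begin{lemma}
\label{lem:k}
In Step 1 we have $k \geq 2 \df M$.
\end{lemma}

\begin{proof}
Let $H$ be the bipartite graph between $\mc D$ and $V$ in which $D$ is joined to
$v$ when $v \notin D$ has a neighbor in $D$. Let $M^*$ be a maximum matching of $G$.
Bins have odd size, so each bin either contains one of the $n-2\nu$ vertices
exposed by $M^*$ or is left by an edge of $M^*$. Choose one such edge for every
bin that has one. The outer ends of the chosen edges are distinct, so $H$ has a
matching of size at least $|\mc D| - (n-2\nu)$.

The current assignment is a matching of $H$ which covers $A$. Augmenting it
gives a maximum matching of $H$ which still covers $A$. The bins that it matches
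to $V \setminus A$ form an independent set, and by (\ref{eq:free}) their number
is at least
\[
|\mc D| - |A| - (n - 2\nu) = 2 \df M.
\]
Lemma~\ref{lem:link} gives a linkage of these bins, and its paths extend to
distinct new nodes.
\end{proof}

It remains to count the rounds. Call a sequence $\mc X_1, \ldots, \mc X_L$ of
independent sets a {\em packing} if each bin $D$ belongs to at most $|D|$ of
them. Define the potential of a frame by
\[
\Phi = \max \big\{ |\mc X_1| + \cdots + |\mc X_L| :
\mc X_1, \ldots, \mc X_L \text{ a packing} \big\}.
\]
Since the bins are disjoint, $0 \leq \Phi \leq n$. Since $\Phi$ depends only on
$A$ and $\mc D$, it is not changed by shifting along a linkage.

\begin{lemma}
\label{lem:phi}
Step 3 decreases $\Phi$ by at most $2gL$, and Step 4 increases $\Phi$ by at least
$k/8$.
\end{lemma}

\begin{proof}
In Step 3, consider the frame just after the shift. Take a largest packing and
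a linkage of each of its $L$ sets. The rest of the step deletes $2g$ bins from
$\Gamma$, which destroys at most $2g$ paths in each linkage. The terminal bins of
the surviving paths form a packing in the new frame.

For Step 4, again take a largest packing with its linkages, and delete every
path which meets $\mc Z$. We lose at most $L|\mc Z|$ paths, and the others lie in
$\Gamma[\mc R]$. If one of them meets $\mc W_j$, then it does so in an initial
segment which starts at $B_j$. Hence at most one path of each linkage meets
$\mc W_j$. Replacing each such segment by the single free bin $B_j'$ gives $L$
linkages in the new frame. The number of these in which $B_j'$ is a terminal bin
is at most
\[
\sum_{D \in \mc W_j} |D| \leq |B_j'| - 1,
\]
because $B_j'$ also contains the row $a(C_j)$. No $S_j$ is a terminal bin. We have
thus obtained a packing of size at least $\Phi - L|\mc Z|$ in which each of the
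bins $B_j'$ and $S_j$ may be used once more.

Let $\mc Y$ be the set of all the bins $B_j'$ and $S_j$. It is independent, since it
is linked by the one-vertex paths $B_j'$ and the arcs $B_j \to S_j$. An edge of $M$
contains at most two of the vertices $v_j$, so
\[
|\mc Y| \geq \frac{k - 2|\mc Z|}{2}.
\]
The smallest set in our packing has at most $n/L$ elements. By the exchange
property of matroids, we can add at least $|\mc Y| - n/L$ elements of $\mc Y$ to
this set while keeping it independent, and the result is still a packing.
Therefore $\Phi$ increases by at least
\[
\frac k2 - (L+1)|\mc Z| - \frac nL .
\]
Step 4 is performed only when $|\mc Z| \leq 2\ell g < k/(8L)$ and $n/L \leq k/8$.
So the increase is at least $k/2 - k/4 - k/8 = k/8$.
\end{proof}

A round which uses Step 3 has $g \geq 1$, and by Lemma~\ref{lem:k} it has
$g \geq (\df M)/(8\ell L)$. Thus it begins with a positive deficit and multiplies
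the deficit by at most $1 - 1/(8\ell L)$. There are at most $8\ell L \ln n + 1$
such rounds.

Next, fix a power of two $K$ and consider the consecutive rounds which begin
with $K \leq \df M < 2K$. Together they add fewer than $2K$ edges to $M$, so their
uses of Step 3 decrease $\Phi$ by at most $4KL$ in total. Each use of Step 4
increases $\Phi$ by at least $k/8 \geq \max\{K/4,\, n/L\}$. Since $0 \leq \Phi \leq n$,
the number of uses of Step 4 among these rounds is at most
\[
\frac{n + 4KL}{\max\{K/4,\, n/L\}} \leq L + 16L.
\]
In the same way, Step 4 is used at most $L$ times while the deficit is zero.
There are at most $\ell$ values of $K$. The algorithm therefore stops after
$O(L \log^2 n)$ rounds, and part~\ref{item:approx} is proved.

Finally, take $L = \lceil \sqrt n\, \rceil$. In time $\Ot(\sqrt n)$ we obtain a
matching of deficit less than $4\sqrt n$, and at most $4\sqrt n + 1$ applications
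of Lemma~\ref{lem:one} turn it into a maximum matching and confirm that it is
one. This proves part~\ref{item:exact}.

\end{document}
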